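\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title{Meteor process and the Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
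The meteor, or potlatch, process moves mass on a graph at Poisson times. It is not reversible, and no formula for its stationary distribution is known. This distribution is studied here through its potential, which records how much mass each vertex has emitted. On the two-dimensional torus of side $n$, both extremes of the potential are shown to converge in distribution after centering, and they belong to different universality classes. The maximum is centered at $\sqrt{8/\pi}\,(\log n-\frac38\log\log n)$ and is governed by critical Gaussian multiplicative chaos. The minimum is centered at $-(2+1/\pi)\log n$ and is governed by a subcritical chaos. On $\Z^d$, for every $d$, the fluctuations of the mass converge to the Laplacian of the Gaussian free field. On $\Z$, the net flow and the tracer particle have exponential tails uniformly in time, which proves two conjectures of Burdzy.
\end{abstract}

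\maketitle

\section{Introduction}

Every vertex of a graph carries a non-negative mass and a Poisson clock of rate 1, and the clocks are independent. When the clock at $x$ rings, we say that a meteor hits $x$. The vertex is then emptied and its mass is shared equally by its neighbors. This is the meteor process of \cite{BBPS,B}. On $\Z^d$ it is a case of the potlatch process of Liggett and Spitzer \cite{LS}.

The stationary distribution and its covariances were found in \cite{LS} and again in \cite{B}. The variance of the mass in a cube grows like the surface of the cube, and on $\Z$ the net flow across an edge has bounded variance \cite{B}. Thus the mass is spread much more evenly than an i.i.d.\ field. As noted in \cite{BB}, little has been known about the stationary distribution beyond two moments. The purpose of this paper is to identify its fluctuations, both typical and extreme.

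The natural object is the \emph{potential} $U$, the solution with mean zero of $\Delta U=M-1$ on a torus, where $M$ is the stationary mass. Up to an additive constant, $U(x)$ is the total mass ever thrown out of $x$. Its gradients measure net flows, and its extremes mark the most and the least eroded vertices.

Section \ref{sec:pre} gives bounds on all moments of the mass and on the rate at which it forgets the past. Section \ref{sec:flow} shows that $M-1$ converges to the Laplacian of the Gaussian free field in every dimension, and proves the two conjectures in \cite[Remark 5.3 (i)]{B}. The rest of the paper concerns the two-dimensional torus of side $n$. In Section \ref{sec:coup}, the potential is coupled with the discrete free field, scale by scale. The main results are Theorems \ref{thm:max} and \ref{thm:min}. They imply that
\[
\max U-\sqrt{8/\pi}\,\Bigl(\log n-\tfrac38\log\log n\Bigr)
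\qquad\text{and}\qquad
-\min U-(2+1/\pi)\log n
\]
converge to randomly shifted Gumbel distributions. The maximum behaves like that of the free field. The minimum does not, even to leading order, since $2+1/\pi\approx2.32$ while $\sqrt{8/\pi}\approx1.60$. It is created by vertices which meteors have missed for a time of order $\log n$.

We now review related work. For the planar discrete free field, convergence of the maximum was proved in \cite{BDZ} and the extremal process was described in \cite{DZ,BL,BL2,BGL}. We use these descriptions. Limit laws are known for some non-Gaussian logarithmically correlated fields, among them the sine-Gordon field \cite{BH}, the circular $\beta$-ensemble \cite{PZ} and local times at the cover time \cite{LSa}. For Ginzburg--Landau interfaces, tightness of the maximum was proved in \cite{SWZ}. The idea of coupling with the free field one scale at a time is taken from \cite{BH}. The principle that failures of a coupling may be too rare to affect the maximum appears in \cite{SWZ}. Those two papers rely on a Gibbs description of the field, which is not available here. The closest analogue of our result on the minimum is the branching random walk whose last generation is perturbed by independent variables with exponential tails \cite{BG,GM}. In the meteor process the perturbation is produced by the dynamics and is not independent of the field. In the physics literature, suppression of density fluctuations has been linked to conservation of the center of mass \cite{HL}, a property of every meteor hit.

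Our main tool is the smoothing process, the dual introduced in \cite{LS}. Its Dirichlet energy decreases \cite{BB}. Elboim, Peres and Peretz \cite{EPP} computed the decrements and used them to estimate the variance of its limit. We read their computation path by path: it says that a certain martingale has a \emph{deterministic} total quadratic variation. A second relation of the same kind, with a Green function in place of the Laplacian, controls exponential moments of the potential.

\section{Construction and basic properties}\label{sec:pre}

Unless stated otherwise, the graph is the torus $\calC_n^d$, $n\ge3$, with vertex set $V=\{0,\dots,n-1\}^d$. We write $Q_n$ for the unique stationary distribution with average mass 1 \cite{BBPS}. By \cite[Theorem 3.1]{B}, the $Q_n$ converge to a stationary distribution $Q_\infty$ for the process on $\Z^d$.

Let $Pf(x)$ be the average of $f$ over the neighbors of $x$. Let $\Delta=P-I$ and let $p_t(x,y)$ be the kernel of $e^{t\Delta}$. We write
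\[
\langle f,f'\rangle=\sum_xf(x)f'(x),\qquad
\calE(f)=-\langle f,\Delta f\rangle=\frac1{2d}\sum_{\text{edges }\{x,y\}}(f(x)-f(y))^2 .
\]
The average of $f$ over $V$ is $\bar f$, and $\Pi f=f-\bar f$. The indicator of $y$ is $\bone_y$. We use $|\cdot|_p$ for norms of deterministic functions, with respect to counting measure in space and Lebesgue measure in time, and $\|\cdot\|_p$ for norms of random variables. The eigenvalues $\lambda(k)\in[0,2]$ of $-\Delta$ are indexed by the Fourier modes $k$ and satisfy
\begin{equation}\label{count}
\#\{k\ne0:\lambda(k)\le\rho\}\le Cn^d\rho^{d/2},\qquad\rho>0.
\end{equation}

Constants $c,C\in(0,\infty)$ may change from line to line and never depend on $n$. For $p\ge2$, the symbol $C_p$ denotes a quantity \emph{bounded by} $(Cp)^C$. Optimizing Markov's inequality over $p$ shows that
\begin{equation}\label{tail}
\|X\|_p\le C_pa\ \text{ for all }p\ge2\quad\Longrightarrow\quad
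\P(|X|>ua)\le C\exp(-u^c)\ \text{ for all }u\ge1 .
\end{equation}

Let $\{N^y_t,t\in\R\}$, $y\in V$, be the Poisson processes of hits and let $\wt N^y_t=N^y_t-t$. A hit at $y$ acts on the mass by a linear map $\calT_y$. This map and its adjoint are
\[
\calT_y\mu=\mu+\mu(y)\Delta\bone_y,\qquad\calT^*_yf=f+\Delta f(y)\bone_y .
\]
Thus $\calT_y^*$ replaces $f(y)$ by $Pf(y)$. Since $\calE(\bone_y)=1$,
\begin{equation}\label{ident}
\calE(\calT_y^*f)=\calE(f)-(\Delta f(y))^2,\qquad
\langle1,\calT^*_yf\rangle=\langle1,f\rangle+\Delta f(y),\qquad
\Delta\calT_y^*=\calT_y\Delta .
\end{equation}
For $r\le s$, let $M_{r,s}(x)$ be the mass at $x$ at time $s$ when every vertex has mass 1 at time $r$. For $p=2$, the rate in part (ii) below was found in \cite{BB}.

\begin{proposition}\label{prop:mom}
The limit $M_s=M_{-\infty,s}=\lim_{r\to-\infty}M_{r,s}$ exists a.s.\ and is the stationary meteor process. Let $p\ge2$ and $-\infty\le r'\le r\le s$.

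(i) For every $f$, we have $\|\langle M_{r,s}-1,f\rangle\|_p\le(p-1)\calE(f)^{1/2}$, with equality when $p=2$ and $r=-\infty$. In particular, $\|M_{r,s}(x)\|_p\le p$ and $\E M_s(x)^2=2$.

(ii) $\|M_{r',s}(x)-M_{r,s}(x)\|_p\le C_p(1+s-r)^{-(d+2)/4}$.
\end{proposition}

\begin{proof}
{\it Step 1}.
We may take $s=0$. Let $f_t$ be obtained from $f_0=f$ by applying $\calT_y^*$ for the hits in $(-t,0]$, the most recent hit first. This is the smoothing process. We have $\Sigma_t:=\langle1,f_t\rangle=\langle M_{-t,0},f\rangle$. Since $\sum_y\Delta f_t(y)=0$, the process $\Sigma$ is a bounded martingale. Hence $M_{-t,0}$ converges. The limiting process is a stationary meteor process with average mass 1. By \eqref{ident}, the sum of the squared jumps of $\Sigma$ is
\begin{equation}\label{qv}
[\Sigma]_t=\calE(f_0)-\calE(f_t).
\end{equation}
Burkholder's inequality \cite{Bu} says that $\|X_t-X_0\|_p\le(p-1)\|[X]_t^{1/2}\|_p$ for a martingale $X$. This gives the inequality in (i).

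\medskip
{\it Step 2}.
We will show that
\begin{equation}\label{decay}
\|\calE(f_t)^{1/2}\|_p\le C_p|f|_1(1+t)^{-(d+2)/4}.
\end{equation}
Together with \eqref{qv} and Burkholder's inequality, this gives (ii) and the equality in (i). Since $\calE^{1/2}$ is a seminorm, we may assume that $f=\bone_x$. Then $|f_t|_1=\Sigma_t$ and $\|\Sigma_t\|_p\le p$.

We use Nash's argument. Splitting the Fourier modes at $\lambda=\rho$ and applying \eqref{count}, we get
\[
\calE(f_t)\le C\rho^{1+d/2}\Sigma_t^2+\rho^{-1}|\Delta f_t|_2^2 .
\]
Choose $\rho$ so that the first term equals $\calE(f_t)/2$. Then $|\Delta f_t|_2^2\ge c\,\calE(f_t)^{1+\theta}\Sigma_t^{-2\theta}$, where $\theta=2/(d+2)$ and the right hand side is read as 0 if $f_t=0$.

Let $q=p/2$ and $z(t)=\|\calE(f_t)\|_q$. We have $a^q-(a-b)^q\ge a^{q-1}b$ for $0\le b\le a$. So \eqref{ident} and H\"older's inequality yield
\[
(z^q)'\le-\E\bigl(\calE(f_t)^{q-1}|\Delta f_t|_2^2\bigr)
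\le-c\,\E\bigl(\calE(f_t)^{q+\theta}\Sigma_t^{-2\theta}\bigr)
\le-c\,z^{q+\theta}\|\Sigma_t\|_p^{-2\theta}.
\]
Since $z(0)=1$, it follows that $z(t)^{-\theta}\ge1+cp^{-1-2\theta}t$. This is \eqref{decay}.
\end{proof}

We will write $\int u\,d\wt N$ for $\sum_y\int u(s,y)\,d\wt N^y_s$. Bounds involving $C_p$ need only be proved when $p$ is a power of 2. For such $p$ we record a standard inequality with an explicit constant.

\begin{lemma}\label{lem:int}
If $u$ is predictable and $\|u(s,y)\|_p\le w(s,y)$ for all $s$ and $y$, then $\|\int u\,d\wt N\|_p\le p^2(|w|_2+|w|_\infty)$.
\end{lemma}

\begin{proof}
Let $a=|w|_2+|w|_\infty$. The case $p=2$ follows from the isometry. The quadratic variation of the integral is $\sum_y\int u^2\,ds+\int u^2\,d\wt N$, and $|w^2|_2+|w^2|_\infty\le a^2$. By Burkholder's inequality and induction, $\|\int u\,d\wt N\|_p^2\le p^2(1+p^2/4)a^2\le p^4a^2$.
\end{proof}

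Let $O_{r,s}(x)$ be the total mass thrown out of $x$ by the process $M_{r,\cdot}$ during $(r,s]$. In the language of sandpiles, this is the odometer. We have $M_{r,s}=1+\Delta O_{r,s}$. Hence a hit at $y$ replaces $O(y)$ by $1+PO(y)$, that is,
\begin{equation}\label{odo}
O\ \mapsto\ \calT_y^*O+\bone_y .
\end{equation}
Let $h_T=O_{-T,0}-T$. Since $dO_{r,s}=(1+\Delta O_{r,s})\,ds+M_{r,s-}\,d\wt N_s$, Duhamel's formula gives
\begin{equation}\label{duhamel}
h_T(x)=\sum_y\int_{-T}^0p_{-s}(x,y)M_{-T,s-}(y)\,d\wt N^y_s .
\end{equation}
The \emph{potential} $U$ is defined by
\[
\Delta U=M_0-1,\qquad\bar U=0 .
\]
It is a function of the stationary configuration, and $U=\lim_{T\to\infty}\Pi O_{-T,0}$, a.s.

\section{Fluctuations and flows}\label{sec:flow}

The first theorem says that $M_0-1$ converges to the Laplacian of the Gaussian free field. Joint convergence for several test functions follows by linearity.

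\begin{theorem}\label{thm:clt}
Let $d\ge1$ and let $f\in C^2(\R^d)$ have compact support. Under $Q_\infty$, as $k\to\infty$,
\[
k^{1-d/2}\sum_{x\in\Z^d}(M_0(x)-1)f(x/k)
\]
converges to the centered normal distribution with variance $\sigma^2=\frac1{2d}\int|\nabla f|^2$.
\end{theorem}

\begin{proof}
Since $Q_n\to Q_\infty$, it is enough to prove the claim under $Q_n$ whenever $n=n(k)$ grows fast enough. Run the smoothing process from $f_0=k^{1-d/2}f(\cdot/k)$ until time $t=k^3$. We have
\[
\calE(f_0)\to\sigma^2,\qquad|f_0|_1\le Ck^{1+d/2},\qquad|\Delta f_0|_4^4\le Ck^{-4-d}.
\]
By \eqref{decay}, $\E\calE(f_t)\to0$. So $\Sigma_\infty-\Sigma_t\to0$ and $[\Sigma]_t\to\sigma^2$ in probability.

By the last identity in \eqref{ident}, $\Delta f_s=\sum_z\Delta f_0(z)\mu^z_s$, where $\mu^z$ is the meteor process started from $\bone_z$ and driven by the reversed clocks. Let $\mu_s=\sum_z\mu_s^z$. By Jensen's inequality and shift invariance,
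\[
\E|\Delta f_s|_4^4\le\sum_z(\Delta f_0(z))^4\sum_y\E\bigl(\mu_s(y)^3\mu^z_s(y)\bigr)
=|\Delta f_0|_4^4\,\E\mu_s(0)^4\le Ck^{-4-d}.
\]
Let $j$ range over the jumps of $\Sigma$ on $[0,t]$. It follows that $\E\sum j^4\le Ck^{-1-d}$, so $\max|j|\to0$ in probability.

We finish as in \cite{Mc}. The stochastic exponential
\[
e^{i\theta(\Sigma_t-\Sigma_0)}\prod_j(1+i\theta j)e^{-i\theta j}
\]
stays bounded by $\exp(\theta^2\calE(f_0)/2)$, so it has mean 1. The product is bounded and converges in probability to $e^{\theta^2\sigma^2/2}$. Hence $\E e^{i\theta(\Sigma_t-\Sigma_0)}\to e^{-\theta^2\sigma^2/2}$.
\end{proof}

Now let $d=1$. Following \cite[Section 5]{B}, let $F^x_t$ be the net flow from $x$ to $x+1$ during $[0,t]$. Define $\Gamma^k_t$ by $\Gamma^0_t=-F^{-1}_t$ and $\Gamma^{k+1}_t-\Gamma^k_t=M_t(k)$. The position $H^y_t$ of the tracer particle with label $y\in\R$ is the integer $k$ for which $\Gamma^k_t\le y<\Gamma^{k+1}_t$. It was conjectured in \cite{B} that all moments of $F^0_t$ and of $H^y_t-H^y_0$ are bounded in $t$.

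\begin{theorem}\label{thm:flow}
Under $Q_\infty$ on $\Z$, for all $t,r\ge0$ and $y\in\R$,
\[
\P(|F^0_t|\ge r)\le Ce^{-cr},\qquad\P(|H^y_t-y|\ge r)\le Ce^{-cr}.
\]
\end{theorem}

\begin{proof}
Consider first the stationary process on $\calC_n$. Let $O$ be its odometer over $(0,t]$, so that $\Delta O=M_t-M_0$. If $\Delta f=\bone_0-\bone_1$ then
\[
2F^0_t=O(0)-O(1)=\langle M_t-M_0,f\rangle .
\]
We have $\calE(f)=f(1)-f(0)$ and $\calE(f)\ge(f(1)-f(0))^2/2$, so $\calE(f)\le2$. Proposition \ref{prop:mom} (i) gives $\|F^0_t\|_p\le\sqrt2(p-1)$. It also gives $\|\sum_{x\in I}(M_t(x)-1)\|_p\le p-1$ for every interval $I$.

On $\Z$, the flow $F^0_t$ is a linear function of a.s.\ finitely many initial masses, with coefficients determined by a.s.\ finitely many clocks (see the proof of \cite[Proposition 2.1]{B}). So both bounds pass from $Q_n$ to $Q_\infty$. Hence $\|\Gamma^k_t-k\|_p\le3p$. Thus $F^0_t$ and $\Gamma^k_t-k$ have exponential tails, uniformly in $k$ and $t$.

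If $H^y_t\ge y+r$ then $\Gamma^k_t-k\le-r$ for $k=\lceil y+r\rceil$. If $H^y_t\le y-r$ then $\Gamma^k_t-k>r-1$ for $k=\lfloor y-r\rfloor+1$. The theorem follows.
\end{proof}

\section{Coupling with the free field}\label{sec:coup}

From now on $d=2$ and $g=2/\pi$. The numbers $1,2,4,\dots$ will be called dyadic. Let $G$ be the inverse of $-\Delta$ on functions with mean zero, extended by $G1=0$. We will use the standard facts that
\begin{equation}\label{green}
G(x,y)\le g\log\frac n{1+\dist(x,y)}+C,\qquad G(0,0)=g\log n+\text{const}+o(1),
\end{equation}
and that $G(\lfloor nx\rfloor,\lfloor ny\rfloor)$ converges off the diagonal to the Green function of the unit torus. The centered Gaussian field with this limiting covariance is the continuum free field $\Phi$.

Let $q_t(x,y)=p_t(x,y)-n^{-2}$. By \eqref{count},
\begin{equation}\label{heat}
|q_t(x,\cdot)|_\infty+|q_t(x,\cdot)|_2^2\le\frac C{1+t},\qquad
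|\Delta q_t(x,\cdot)|_2^2+\calE(q_t(x,\cdot))\le\frac C{(1+t)^2}.
\end{equation}
Let $J=(I+P)/2$ and $\kappa_t=\Pi J^{\lfloor2t\rfloor}(I+J)^{1/2}$. The eigenvalues of $\kappa_t-\sqrt2q_t$ are bounded by $C(\lambda+t\lambda^2)e^{-t\lambda}$, so
\begin{equation}\label{kappa}
|\kappa_t(x,\cdot)-\sqrt2q_t(x,\cdot)|_2^2\le Ct^{-3},\qquad t\ge1 .
\end{equation}
Given independent two-sided Brownian motions $W^y$ and an integer $T\ge0$, let
\[
\varphi_T(x)=\sum_y\int_{-\infty}^{-T}\kappa_{-s}(x,y)\,dW^y_s .
\]
The covariance of $\varphi_T$ is $\frac12\sum_{k\ge2T}\Pi J^{2k}(I+J)=J^{4T}G$. Hence $\varphi:=\varphi_0$ is the discrete Gaussian free field with mean zero on the torus, and $\varphi_T$ has the distribution of the local average $J^{2T}\varphi$. The variances of $\varphi(x)-\varphi_1(x)$ and of $\varphi_T(x)-\varphi_{2T}(x)$ are bounded by a constant.

The next theorem says that the potential is the sum of a smoothed free field and an independent odometer of the recent past, up to a small error.

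\begin{theorem}\label{thm:coup}
Let $\delta=1/60$. The families $N$ and $W$ can be constructed on one probability space so that the following holds.

(i) The $\sigma$-fields generated by the increments of $(N,W)$ on the intervals $(-1,0]$, $(-2,-1]$, $(-4,-2],\dots$ are independent.

(ii) For all dyadic $T\le n$, $x\in V$ and $p\ge2$, the field $\Psi_T=h_T+\varphi_T$ satisfies
\[
\|U(x)-\Psi_T(x)\|_p\le C_pT^{-\delta}.
\]
\end{theorem}

\begin{proof}
{\it Step 1}.
Fix $x$ and write $q(s,y)=q_{-s}(x,y)$. Let $1\le S\le T$. By \eqref{duhamel},
\begin{equation}\label{incr}
\Pi(h_T-h_S)(x)=\int_{(-T,-S]}qM_{-T,s-}\,d\wt N+\int_{(-S,0]}q\,(M_{-T,s-}-M_{-S,s-})\,d\wt N .
\end{equation}
By Proposition \ref{prop:mom} (ii), Lemma \ref{lem:int} applies to the last integral with $w=C_p|q|/(1+S+s)$. By \eqref{heat}, $|w|_\infty\le C_p/S$ and
\[
|w|_2^2\le C_p\int_0^S(1+t)^{-1}(1+S-t)^{-2}\,dt\le C_p/S .
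\]
So the last integral in \eqref{incr} has $L^p$ norm at most $C_pS^{-1/2}$.

Lemma \ref{lem:int} also gives $\|\bar h_T\|_p\le C_p\sqrt T/n$, which is at most $C_pT^{-1/2}$ for $T\le n$. Applying it to the first integral in \eqref{incr} as well, we obtain, for later use,
\begin{equation}\label{cont}
\|h_T(x)-h_S(x)\|_p\le C_p\Bigl(\frac{1+T-S}T\Bigr)^{1/2},\qquad1\le T/2\le S\le T\le n .
\end{equation}

\medskip
{\it Step 2}.
Fix a dyadic $T\le n^3$ and let $\ell$ be the largest dyadic number not exceeding $T^{1/10}$. In this step and the next, all integrals are over $(-2T,-T]\times V$. Divide $V$ into rectangles $\Lambda$ with sides in $[\ell^2,2\ell^2)$, and divide $(-2T,-T]$ into intervals of length $\ell^2$. The products of these intervals and rectangles will be called blocks. Divide each block $B$ into $\ell$ cells of the form $(r,r+\ell]\times\Lambda$. We write $|B|$ for the volume of $B$.

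For $(s,y)$ in such a cell, let $\wh M(s,y)$ be the mass at $y$ at time $s-$ in the following process. It starts at time $r$ with mass 1 at every vertex of $\Lambda$, and all mass leaving $\Lambda$ is removed. Then $\wh M(s,y)$ depends only on the hits in the cell, and $0\le\wh M(s,y)\le M_{r,s-}(y)$. The mean of $X=M_{r,s-}(y)-\wh M(s,y)$ is the probability that a continuous time random walk started from $y$ leaves $\Lambda$ within time $s-r$. If $\dist(y,\Lambda^c)>2\ell$, this is at most $e^{-c\ell}$, and interpolation between $L^1$ and $L^{2p}$ gives $\|X\|_p\le2pe^{-c\ell/(2p)}\le C_p/\ell$. Using Proposition \ref{prop:mom}, we get for $r'=-2T$ and for $r'=-\infty$,
\begin{equation}\label{local}
\|M_{r',s-}(y)-\wh M(s,y)\|_p\le C_p\rho(s,y),\qquad
\rho(s,y)=\frac1{1+s-r}+\bone_{\{\dist(y,\Lambda^c)\le2\ell\}} .
\end{equation}
The average of $\rho^2$ over every cell is at most $C/\ell$.

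Let $q_B$ be the average of $q$ over $B$, and let $\wh q=q_B$ on $B$. By \eqref{heat} and the Poincar\'e inequality in each block,
\begin{equation}\label{qhat}
|q_B|\le C/T,\qquad\sum_Bq_B^2|B|\le C,\qquad|q-\wh q|_2^2\le C\ell^4/T\le C/\ell .
\end{equation}
Let $X_B=\int_B\wh M\,d\wt N$. Lemma \ref{lem:int} with $w=C_p(|q-\wh q|+|\wh q|\rho)$ gives
\begin{equation}\label{blocks}
\Bigl\|\int qM_{-2T,s-}\,d\wt N-\sum_Bq_BX_B\Bigr\|_p\le C_p\ell^{-1/2}.
\end{equation}

\medskip
{\it Step 3}.
The variable $X_B$ is a sum of $\ell$ i.i.d.\ centered terms, one for each cell. By Lemma \ref{lem:int}, $\|X_B\|_p\le C_p|B|^{1/2}$ and each term has $L^3$ norm at most $C(|B|/\ell)^{1/2}$. By \eqref{local} and $\E M_s(y)^2=2$, the variance of $X_B$ is $(2+O(\ell^{-1/2}))|B|$. The Berry--Esseen theorem for the Wasserstein distance now yields a centered normal variable $X_B'$ with variance $2|B|$ such that $\|X_B-X_B'\|_1\le C|B|^{1/2}\ell^{-1/2}$. (For bounded $\ell$, any coupling will do.) Interpolating between $L^1$ and $L^4$,
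\[
\|X_B-X_B'\|_2\le C|B|^{1/2}\ell^{-1/6}.
\]

We construct the increments of $W$ in $B$ so that $\sqrt2\int_BdW=X_B'$, sampling the rest from the conditional distribution given this integral. We do so independently for all blocks and all dyadic $T\le n^3$. At all other times we take $W$ independent of everything else. The construction does not depend on $x$ and it has property (i).

Let $a_B=|q_B||B|^{1/2}$, so that $a_B\le C\ell^3/T$ and $\sum a_B^2\le C$. Rosenthal's inequality, whose constant is at most $Cp$, gives for $p\ge4$,
\[
\Bigl\|\sum_Bq_B(X_B-X_B')\Bigr\|_p\le C_p\Bigl(\ell^{-1/6}+\Bigl(\sum_Ba_B^4\Bigr)^{1/4}\Bigr)\le C_p\ell^{-1/6}.
\]
The variable $\varphi_T(x)-\varphi_{2T}(x)-\sum_Bq_BX_B'$ is centered normal. By \eqref{kappa} and \eqref{qhat}, its variance is at most $C/\ell$. Combining these estimates with \eqref{blocks} and Step 1, we obtain
\begin{equation}\label{onescale}
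\|\Pi(h_{2T}-h_T)(x)-(\varphi_T-\varphi_{2T})(x)\|_p\le C_pT^{-\delta}.
\end{equation}

\medskip
{\it Step 4}.
Let $T'$ be the dyadic number in $(n^3,2n^3]$. We have $U-\Pi h_{T'}=-G(M_0-M_{-T',0})$ and $|G(x,y)|\le C\log n$. So Proposition \ref{prop:mom} (ii) gives $\|U(x)-\Pi h_{T'}(x)\|_p\le C_p(\log n)/n$. Also $\Var\varphi_{T'}(x)\le Cn^2e^{-cn}$. Sum \eqref{onescale} over the dyadic scales from $T$ to $T'/2$ and use the bound on $\bar h_T$ from Step 1. This proves (ii).
\end{proof}

For dyadic $T\le n/2$, let
\[
e_T=\Psi_{2T}-\Psi_T=h_{2T}-h_T-(\varphi_T-\varphi_{2T}).
\]
Then $\|e_T(x)\|_p\le C_pT^{-\delta}$. It will be essential that $e_T$ is a function of the increments of $(N,W)$ on $(-2T,0]$, and that these increments are independent of $\varphi_{2T}$.

\section{Maximum of the potential}\label{sec:max}

We begin with the facts about the free field that we need. Let
\[
\alpha=2/\sqrt g=\sqrt{2\pi},\qquad m_n=2\sqrt g\log n-\tfrac34\sqrt g\log\log n .
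\]
Fix $\beta=3>\alpha$ and write $\Theta(u)=\sum_xe^{\beta(u(x)-m_n)}$. Let $D=(0,1)^2$ and $D_n=\{2,\dots,n-2\}^2$. Let $\varphi^D$ be the free field with zero values outside $D_n$, whose covariance is the Green function of simple random walk killed on leaving $D_n$. Call $x\in D_n$ a \emph{peak} if $\varphi^D(x)$ is the largest value of $\varphi^D$ within distance $\sqrt n$ of $x$.

\smallskip
(F1) The variables $\Theta(\varphi^D)$ are tight \cite[Theorem 2.6]{BL}.

(F2) Fix $L$. The probability that two vertices with $\varphi^D\ge m_n-L$ are at a distance in $[r,n/r]$ tends to 0 as $n\to\infty$ and then $r\to\infty$ \cite[Theorem 1.1]{DZ}.

(F3) Consider the point process of the triples $(x/n,\ \varphi^D(x)-m_n,\ \varphi^D(x)-\varphi^D(x+\cdot))$, where $x$ runs over the peaks. It converges in distribution to a Poisson process with random intensity $Z^D(dx)\otimes e^{-\alpha u}du\otimes\nu(d\omega)$. Here $\nu$ is a deterministic probability measure on $[0,\infty)^{\Z^2}$ and $Z^D$ is an a.s.\ finite measure on $D$ with full support \cite[Theorem 2.1]{BL}.

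(F4) The measure $Z^D$ can be realized as a constant multiple of the critical chaos $e^{\alpha\Phi^D}$ of the continuum free field $\Phi^D$ in $D$; see \cite[Theorem 2.9]{BL2} and \cite[Section 2]{BGL}. By construction, adding a continuous function $u$ to $\Phi^D$ multiplies $Z^D$ by $e^{\alpha u}$.
\smallskip

The Markov property of the pinned field $\varphi-\varphi(0)$ gives the decomposition
\begin{equation}\label{markov}
\varphi=\varphi^D+\chi_n-\xi_n,\qquad\xi_n=n^{-2}\sum_x\varphi^D(x),
\end{equation}
where $\chi_n$ is a Gaussian field, independent of $\varphi^D$ and harmonic in $D_n$. Its covariance is $G$ minus the covariance of $\Pi\varphi^D$. By the usual asymptotics of Green functions, this covariance converges off the diagonal and the variances are bounded on compact subsets of $D$. Gradient estimates for harmonic functions then show that $\chi_n(\lfloor n\,\cdot\rfloor)$ converges in distribution, locally uniformly in $D$, to a continuous field $\chi$. Take $\chi$ independent of $\Phi^D$, let $\xi=\int_D\Phi^D$, and define
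\[
Z_+(dx)=e^{\alpha(\chi(x)-\xi)}Z^D(dx).
\]
This is the critical chaos $e^{\alpha\Phi}$ of the field $\Phi=\Phi^D+\chi-\xi$ on the unit torus.

\begin{theorem}\label{thm:max}
There is $c_+\in(0,\infty)$ such that for every continuous function $f$ on the unit torus,
\[
\lim_{n\to\infty}\P\Bigl(\max_{x\in V}\bigl(U(x)+f(x/n)\bigr)\le m_n\Bigr)=\E\exp\Bigl(-c_+\int e^{\alpha f}\,dZ_+\Bigr).
\]
In particular, $\max U-m_n$ converges in distribution to $\alpha^{-1}(X+\log(c_+Z_+(D)))$, where $X$ is a standard Gumbel variable independent of $Z_+$.
\end{theorem}

The proof has two parts. For fixed $T$, the field $\Psi_T$ is a local function of a free field and of independent noise, so its maximum can be read off from (F3). The error $U-\Psi_T$ is not uniformly small, but we will show that it is small at all high points. Heuristically, the number of vertices which $\varphi_{2T}$ leaves as candidates for the maximum is polynomial in $T$, uniformly in $n$. The error $e_T$ is independent of the location of these candidates, and the probability that it is large decays faster than any power of $T$.

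The following two lemmas will be proved at the end of the section.

\begin{lemma}\label{lem:h}
Let $1\le T\le n$.

(i) For every $b>0$ there is $C=C(b)$ such that $\E e^{bh_T(x)}\le CT^C$.

(ii) Let $k\ge30T$ be an integer. With probability at least $1-e^{-k}$, the value of $h_T(x)$ does not change when all hits at graph distance greater than $k$ from $x$ are deleted.
\end{lemma}

\begin{lemma}\label{lem:fixed}
We have $0<Z_+(D)<\infty$, a.s. For every fixed dyadic $T$, Theorem \ref{thm:max} holds with $\Psi_T$ in place of $U$ and some $c_T\in(0,\infty)$ in place of $c_+$.
\end{lemma}

We also note that $\Theta(\varphi)$ is tight. Indeed, $V$ is covered by nine shifts of $\{x:x/n\in[1/4,3/4]^2\}$, and the sum over this set is tight by (F1) and \eqref{markov}. Let $\Theta^*$ be the maximum of $\Theta(\varphi_T)$ over dyadic $T\le n$. The function $\Theta$ is convex, and $\varphi_T$ has independent symmetric increments as $T$ decreases to 0. L\'evy's reflection argument gives $\P(\Theta^*>L)\le2\P(\Theta(\varphi)>L)$. So $\Theta^*$ is tight.

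\begin{proof}[Proof of Theorem \ref{thm:max}]
{\it Step 1}.
Let $T_*$ be the largest dyadic number not exceeding $n$. By Theorem \ref{thm:coup}, \eqref{tail} and a union bound, $\max_x|U(x)-\Psi_{T_*}(x)|\to0$ in probability. So it is enough to study $\Psi_{T_*}$.

Consider dyadic $T<T_*$ and $S\le2T$. The field $X=\Psi_S-\varphi_{2T}=h_S+(\varphi_S-\varphi_{2T})$ satisfies $\E e^{2\beta X(x)}\le CT^C$, by Lemma \ref{lem:h} (i). For $a\ge1$, let $B(x)=\{|e_T(x)|>aT^{-\delta/2}\}$. We have $\P(B(x))\le(C_pa^{-1}T^{-\delta/2})^p$. Fixing a large $p$ and using the Cauchy--Schwarz inequality,
\[
\E\bigl(e^{\beta X(x)}\bone_{B(x)}\bigr)\le Ca^{-1}T^{-2}.
\]
The pair $(X,e_T)$ is independent of $\varphi_{2T}$. Hence, for every $y\in\R$,
\begin{equation}\label{bad}
\P\bigl(\exists x:\ \Psi_S(x)\ge m_n-y\text{ and }B(x)\text{ holds}\bigm|\varphi_{2T}\bigr)
\le Ce^{\beta y}\Theta(\varphi_{2T})a^{-1}T^{-2}.
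\end{equation}

Let $A=A(T_0,y,a)$ be the event that none of the events in \eqref{bad} occurs, for dyadic $T_0\le T<T_*$ and $S\le2T$. Summing over $S$ and $T$, we get for every $L$,
\[
\P(A^c)\le\P(\Theta^*>L)+CLe^{\beta y}/(aT_0).
\]
Thus $\P(A^c)$ is small, uniformly in $n$, whenever $e^{\beta y}/(aT_0)$ is small.

Let $\eta=a\sum_{T\ge T_0}T^{-\delta/2}$, the sum being over dyadic $T$. We claim that on $A$, for all $x$,
\begin{equation}\label{close}
\Psi_{T_0}(x)\ge m_n-y\ \text{ or }\ \Psi_{T_*}(x)\ge m_n-y+\eta
\quad\Longrightarrow\quad|\Psi_{T_*}(x)-\Psi_{T_0}(x)|\le\eta .
\end{equation}
In the first case, use $S=T_0$ for every $T$. In the second case, use $S=2T$ and downward induction on $T$. If all the errors at scales above $T$ obey their bounds, then $\Psi_{2T}(x)\ge m_n-y$, so $e_T(x)$ obeys its bound too.

\medskip
{\it Step 2}.
Take $a=1$, $y=1+\sup|f|$ and $T_0$ so large that $\eta\le1$. Write $f$ for $f(\cdot/n)$. By \eqref{close}, on $A$,
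\[
\max(\Psi_{T_0}+f+\eta)\le m_n\ \Longrightarrow\ \max(\Psi_{T_*}+f)\le m_n\ \Longrightarrow\ \max(\Psi_{T_0}+f-\eta)\le m_n .
\]
Let $n\to\infty$ and apply Lemma \ref{lem:fixed}. Then let $T_0\to\infty$ along a sequence, not depending on $f$, on which $c_{T_0}$ has a limit $c_+\in[0,\infty]$. Since $\eta$ and $\P(A^c)$ tend to 0, the formula in the theorem follows.

To see that $0<c_+<\infty$, it suffices to show that $\max\Psi_{T_*}-m_n$ is tight. We take $T_0=1$ and use the tightness of $\max\Psi_1-m_n$, given by Lemma \ref{lem:fixed}. First choose $y$ large and then $a$ large. With high probability, $A$ holds and $\max\Psi_1\ge m_n-y$, so $\max\Psi_{T_*}\ge m_n-y-\eta$. Next choose $a=1$ and $y=-y'$ with $y'$ large. With high probability, $A$ holds and $\max\Psi_1<m_n+y'$, so $\max\Psi_{T_*}<m_n+y'+\eta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:h}]
Let $\mu_t$ be obtained from $\mu_0=\bone_x$ by applying $\calT_y$ for the hits in $(-t,0]$, the most recent hit first. This is a meteor process with total mass 1. By \eqref{odo} and the identity $\langle\calT_y^*O+\bone_y,\mu\rangle=\langle O,\calT_y\mu\rangle+\mu(y)$,
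\begin{equation}\label{moved}
\langle h_t,\mu_0\rangle+t\ \text{ is the total mass moved by the process $\mu$ up to time $t$.}
\end{equation}
So $t\mapsto h_t(x)$ is a martingale whose jumps $m\in[0,1]$ are the masses moved by the hits.

A hit at distance greater than $k$ from $x$ matters only if some path of length $k$ from $x$ is traversed by successive hits within time $T$. The probability of this is at most $(4T)^k/k!\le e^{-k}$. This proves (ii).

Let $\calR=(T^{-2}-\Delta)^{-1}$ and $\gamma=\calR(0,0)$. The entries of $\calR$ lie in $[0,\gamma]$. We have $1/2\le\gamma\le T^2$ and, by \eqref{heat}, $\gamma\le C\log(2T)$. Since $\Delta\calR=T^{-2}\calR-I$, the diagonal entries of $\Delta\calR\Delta$ are at most 1. So, for a probability vector $\mu$ and $m=\mu(y)$,
\begin{align}
\langle\calT_y\mu,\calR\calT_y\mu\rangle-\langle\mu,\calR\mu\rangle
&=2m\bigl(T^{-2}\calR\mu(y)-m\bigr)+m^2(\Delta\calR\Delta)(y,y)\notag\\
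&\le-m^2+2\gamma T^{-2}m.\label{resolv}
\end{align}
Summing over the hits, $[h(x)]_T\le\gamma+2\gamma T^{-2}(T+h_T(x))$.

The stochastic exponential of $2bh(x)$ has mean at most 1. Since $1+u\ge e^{u-u^2/2}$ for $u\ge0$, it dominates $\exp(2bh_T(x)-2b^2[h(x)]_T)$. Hence
\[
\E\exp\bigl((2b-4b^2\gamma T^{-2})h_T(x)\bigr)\le e^{6b^2\gamma}.
\]
If $T$ exceeds a constant depending on $b$, the coefficient of $h_T(x)$ is at least $b$, and (i) follows by Jensen's inequality. For smaller $T$, the bound $\sum_y(e^{b\mu(y)}-1)\le e^b$ gives $\E e^{bh_T(x)}\le\exp(Te^b)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:fixed}]
Let $K=J^{2T}$. This is a symmetric Markov kernel of range $2T$. We may assume that $\Psi_T=K\varphi+h_T$, with $h_T$ independent of $(\varphi^D,\chi_n)$. Let $D_\eps=[\eps,1-\eps]^2$ and $V_\eps=\{x:x/n\in D_\eps\}$. We consider only those $\eps$ for which $Z^D(\partial D_\eps)=0$, a.s.; this excludes at most countably many values. Since $\chi_n$ is harmonic, for large $n$,
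\[
\Psi_T=\Psi^D+\chi_n-\xi_n\ \text{ on }V_\eps,\qquad\text{where }\Psi^D=K\varphi^D+h_T .
\]
Constants in this proof may depend on $T$.

\medskip
{\it Step 1}.
Let $h^\infty_T$ be the field $h_T$ on $\Z^2$ and let $\omega$ be an independent sample from $\nu$. Let
\[
X_R=\sup_{|z|\le R}\bigl(h^\infty_T(z)-K\omega(z)\bigr),\qquad c_T=\alpha^{-1}\E e^{\alpha X_\infty}\in(0,\infty].
\]
Suppose that $f$ is continuous on $D_\eps$ and $\max_{V_\eps}|f_n(x)-f(x/n)|\to0$. We will show that
\begin{equation}\label{dirichlet}
\P\Bigl(\max_{V_\eps}(\Psi^D+f_n)\le m_n\Bigr)\to\E\exp\Bigl(-c_T\int_{D_\eps}e^{\alpha f}\,dZ^D\Bigr).
\end{equation}

Let $A_{L,R}(f)$ be the event that every peak $x\in V_\eps$ with $\varphi^D(x)\ge m_n-L$ satisfies
\[
\max_{|z|\le R}\Psi^D(x+z)+f(x/n)\le m_n .
\]
The number of such peaks is tight and they are at least $\sqrt n$ apart. By Lemma \ref{lem:h} (ii), given $\varphi^D$, the restrictions of $h_T$ to their $R$-neighborhoods are within $o(1)$ in total variation of independent copies of the restriction of $h_T^\infty$. So (F3) gives
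\[
\P(A_{L,R}(f))\to\E\exp\Bigl(-\int_{D_\eps}Z^D(dx)\int_{-L}^\infty e^{-\alpha u}\,\P(u+X_R+f(x)>0)\,du\Bigr).
\]
The discontinuities of the test function have intensity zero, because the intensity has a density in $u$. As $L,R\to\infty$, the last expression decreases to the right hand side of \eqref{dirichlet}.

Let $y=1+\sup|f|$ and call $x'\in V_\eps$ high if $\Psi^D(x')\ge m_n-y$. By Lemma \ref{lem:h} (i) and Jensen's inequality, the conditional probability, given $\varphi^D$, that some high $x'$ has $K\varphi^D(x')<m_n-L$ is at most
\[
C\sum_{x'\in V_\eps}e^{2\beta(K\varphi^D(x')-m_n+y)}\bone_{\{K\varphi^D(x')<m_n-L\}}\le Ce^{2\beta y-\beta L}\Theta(\varphi^D).
\]
Every other high vertex is within distance $2T$ of a vertex $x''$ with $\varphi^D(x'')\ge m_n-L$. Outside the event in (F2), the vertex which maximizes $\varphi^D$ within distance $r$ of $x''$ is a peak. Finally, with probability tending to 1, no peak above $m_n-L$ is within distance $R$ of the boundary of $V_\eps$.

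Choose $L$ large and then $R$ large, and let $\eta>0$. We have shown that, outside an event of small limiting probability, $A_{L,R}(f+\eta)$ implies the event in \eqref{dirichlet}, which in turn implies $A_{L,R}(f-\eta)$. This proves \eqref{dirichlet}.

For every $y'$, the conditional probability that $\max_{V_\eps}\Psi^D\ge m_n+y'$ is at most $Ce^{-\beta y'}\Theta(\varphi^D)$. Since $Z^D(D_\eps)>0$, a.s., (F1) and \eqref{dirichlet} imply that $c_T<\infty$.

\medskip
{\it Step 2}.
The variable $\xi_n$ is not independent of $\varphi^D$. We handle it by the Cameron--Martin formula, as in \cite{BGL}. Tilting by $e^{\theta\xi_n}$ adds $\theta u_n$ to $\varphi^D$, where $u_n(x)=\E(\varphi^D(x)\xi_n)$. After rescaling, $u_n$ and $Ku_n$ converge uniformly on $D_\eps$ to the analogous continuum function $u$. By \eqref{dirichlet} and (F4), for all real $\theta$ and $y$,
\begin{align*}
\E\Bigl(e^{\theta\xi_n};\ \max_{V_\eps}(\Psi^D+f_n)\le m_n+y\Bigr)
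&\to\E e^{\theta\xi}\cdot\E\exp\Bigl(-c_T\int_{D_\eps}e^{\alpha(f+\theta u-y)}\,dZ^D\Bigr)\\
&=\E\Bigl(e^{\theta\xi}\exp\Bigl(-c_T\int_{D_\eps}e^{\alpha(f-y)}\,dZ^D\Bigr)\Bigr).
\end{align*}
So $\xi_n$ and $\max_{V_\eps}(\Psi^D+f_n)-m_n$ converge jointly. It follows that \eqref{dirichlet} holds with $f_n-\xi_n$ and $f-\xi$ in place of $f_n$ and $f$. We now condition on the independent field $\chi_n$, which we may assume to converge a.s., and obtain
\begin{equation}\label{bulk}
\P\Bigl(\max_{x\in V_\eps}\bigl(\Psi_T(x)+f(x/n)\bigr)\le m_n\Bigr)\to\E\exp\Bigl(-c_T\int_{D_\eps}e^{\alpha f}\,dZ_+\Bigr).
\end{equation}

\medskip
{\it Step 3}.
For $y\in\R$, let $\Gamma=\{x\in V:\Psi_T(x)\ge m_n-y\}$. As before, $\E(|\Gamma|\mid\varphi)\le Ce^{\beta y}\Theta(\varphi)$, so $|\Gamma|$ is tight. The distribution of $\Gamma$ is shift invariant. Hence, for every $k$ and large $n$,
\[
\P(\Gamma\not\subset V_\eps)\le\P(|\Gamma|>k)+Ck\eps .
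\]
We may therefore let $\eps\to0$ in \eqref{bulk}. The bound on $|\Gamma|$, with $y\to-\infty$, shows that $\max\Psi_T-m_n$ is tight from above. So $Z_+(D)<\infty$, a.s. Positivity of $Z_+(D)$ follows from (F3).
\end{proof}

\section{Minimum of the potential}\label{sec:min}

Let $\Phi_t$ be the field $\Phi$ smoothed by the heat semigroup $\exp(t\nabla^2/4)$. Since $g<2$, the measures $e^{-\Phi_t(x)}dx/\E e^{-\Phi_t(x)}$ form an $L^2$ bounded martingale as $t\downarrow0$. Their limit $Z_-$ is the subcritical chaos $e^{-\Phi}$. Its total mass is positive and finite, a.s. Let
\[
b_n=(2+1/\pi)\log n .
\]

\begin{theorem}\label{thm:min}
There is $c_-\in(0,\infty)$ such that for every continuous function $f$ on the unit torus,
\[
\lim_{n\to\infty}\P\Bigl(\max_{x\in V}\bigl(-U(x)+f(x/n)\bigr)\le b_n\Bigr)=\E\exp\Bigl(-c_-\int e^f\,dZ_-\Bigr).
\]
In particular, $-\min U-b_n$ converges in distribution to $X+\log(c_-Z_-(D))$, where $X$ is a standard Gumbel variable independent of $Z_-$.
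\end{theorem}

The reason is the following. While a vertex waits for a meteor, its odometer stands still and the average odometer grows at rate 1. So the lower tail of $h_T(x)$ is exponential with rate 1, and the number of vertices below $-b$ should be proportional to $e^{-b}\sum_xe^{-\varphi(x)}\approx e^{-b}n^{2+g/2}$. To make this exact, we need to control $\E e^{-Y_T}$, where
\[
Y_T=Ph_T(0)
\]
is the average of $h_T$ over the neighbors of the origin. This exponent is borderline. By recurrence, a vertex which is not hit for a long time can collect almost all the mass of the process $\mu$ in \eqref{moved}. The next lemma, proved at the end of the section, gives just enough room.

\begin{lemma}\label{lem:Y}
There are $c$ and $C$ such that for $1\le T\le n$,
\[
\E\exp\Bigl(-\Bigl(1+\frac c{\log(2T)}\Bigr)Y_T\Bigr)\le CT^C .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:min}]
{\it Step 1}.
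Let $w_T=\E e^{-Y_T}$ and $z_T=n^{-1/\pi}w_T\,\E e^{-\varphi_T(0)}$. By Jensen's inequality, $w_T\ge1$. We will show that $z_T$ tends to a limit $z_\infty\in(0,\infty)$ when $n\to\infty$ and the dyadic number $T\le n$ tends to infinity in any way.

For dyadic $T\le n/2$, we have $Y_{2T}=Y_T+\zeta+e'$, where
\[
\zeta=(\varphi_T-\varphi_{2T})(0),\qquad e'=Pe_T(0)+\Delta(\varphi_T-\varphi_{2T})(0).
\]
The normal variable $\zeta$ has bounded variance and is independent of $Y_T$. By \eqref{count}, $\Var\Delta\varphi_T(0)\le CT^{-2}$, so $\|e'\|_p\le C_pT^{-\delta}$. By \eqref{tail}, the event $B=\{|e'|>T^{-\delta/2}\}$ has probability at most $C\exp(-T^c)$. Lemma \ref{lem:Y} and H\"older's inequality give
\[
\E\bigl(e^{-Y_{2T}}\bone_B\bigr)+\E\bigl(e^{-Y_T-\zeta}\bone_B\bigr)\le CT^C\exp\bigl(-cT^c/\log(4T)\bigr)\le C/T .
\]
Hence $w_{2T}=w_T\,\E e^{-\zeta}\,(1+O(T^{-\delta/2}))$. This means that $z_{2T}=z_T(1+O(T^{-\delta/2}))$, uniformly in $n$.

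Now fix $T$ and let $n\to\infty$. Then $w_T$ has a finite limit, by Lemma \ref{lem:h} (ii) and the bound $Y_T\ge-T$. The variance of $\varphi(0)-\varphi_T(0)$ converges. So, by \eqref{green} and $g/2=1/\pi$, the quantity $z_T$ has a limit in $(0,\infty)$. The claim follows because $T^{-\delta/2}$ is summable over dyadic $T$.

\medskip
{\it Step 2}.
From now on, $T$ is the dyadic number in $[(\log n)^A,2(\log n)^A)$, where $A$ is a large constant. By Theorem \ref{thm:coup} and \eqref{tail}, $\max_x|U(x)-\Psi_T(x)|\to0$ in probability. So it is enough to study $\Psi_T$. By \eqref{cont} and \eqref{tail}, for large $n$,
\begin{equation}\label{shift}
\P\bigl(|Y_T-Y_{T-s}|>T^{-1/8}\bigr)\le n^{-10},\qquad0\le s\le6\log n .
\end{equation}

Let $-\tau_x$ be the time of the last hit at $x$ before time 0, and let $a=\sqrt{\log n}$. We will show that, uniformly in $v\in[0.7\log n,4\log n]$,
\begin{align}
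\P(h_T(0)<-v,\ \tau_0>v-a)&=(1+o(1))\,w_Te^{-v-1},\label{tail1}\\
\P(h_T(0)<-v,\ \tau_0\le v-a)&=o(e^{-v}).\label{tail2}
\end{align}

If $\tau_0=s<T$ then, by \eqref{odo}, $O_{-T,0}(0)=1+PO_{-T,(-s)-}(0)$. The clocks before time $-s$ are not affected by conditioning on $\tau_0=s$. So the conditional distribution of $h_T(0)$ is that of $1-s+Y_{T-s}$.

Let $Y$ be a copy of $Y_T$ independent of $\tau_0$, and let $v_\pm=v+1\pm T^{-1/8}$. We have $\P(\tau_0>6\log n)=n^{-6}$. By \eqref{shift}, for every interval $I$, the probability $\P(h_T(0)<-v,\ \tau_0\in I)$ lies between the two numbers $\P(\tau_0>v_\pm+Y,\ \tau_0\in I)$, up to an error $O(n^{-6})=o(e^{-v})$. Since $\log T=O(\log\log n)$, Lemma \ref{lem:Y} gives
\[
\E\bigl(e^{-Y}\bone_{\{Y<-a\}}\bigr)\le CT^Ce^{-ca/\log(2T)}\to0 .
\]
The variable $\tau_0$ is exponential with mean 1, so
\begin{align*}
\P(\tau_0>v_\pm+Y,\ Y<-a)&=o(e^{-v}),\\
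\P(\tau_0>v_\pm+Y,\ Y\ge-a)&=e^{-v_\pm}(w_T-o(1)).
\end{align*}
The event in the last line implies that $\tau_0>v-a$. This proves \eqref{tail1} and \eqref{tail2}.

\medskip
{\it Step 3}.
For integer $S\ge0$, let
\[
I_S=n^{-2}\sum_xe^{f(x/n)}e^{-\varphi_S(x)}/\E e^{-\varphi_S(x)} .
\]
We will check that $I_T\to\int e^f\,dZ_-$ in distribution. The covariance of $\varphi_S$ is
\[
G_S(x,y):=J^{4S}G(x,y)=G(x,y)-\frac12\sum_{k<4S}J^k(x,y)+\frac{2S}{n^2}.
\]
This is at most $G(x,y)+2S/n^2$, with equality when $\dist(x,y)\ge4S$. Fix $t\in(0,1)$ and let $S=\lfloor tn^2\rfloor$. Since $I$ is a reversed martingale,
\[
\E(I_T-I_S)^2=n^{-4}\sum_{x,y}e^{f(x/n)+f(y/n)}\bigl(e^{G_T(x,y)}-e^{G_S(x,y)}\bigr).
\]
By \eqref{green}, the inequality $g<2$ and dominated convergence, this tends to 0 as $n\to\infty$ and then $t\to0$. For fixed $t$, the Fourier expansion shows that $\varphi_S(\lfloor n\,\cdot\rfloor)$ converges in distribution to $\Phi_t$, in the uniform norm. The claim follows from the definition of $Z_-$.

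\medskip
{\it Step 4}.
In this step we condition on $\varphi_T$, which is independent of the hits in $(-T,0]$. Let $v_x=b_n+\varphi_T(x)-f(x/n)$. We need the probability that $h_T(x)\ge-v_x$ for all $x$. Since $2\sqrt g<1.6$, a union bound shows that $\max|\varphi_T|\le1.6\log n$ with probability tending to 1. So we may assume that all $v_x$ lie in $[0.7\log n,4\log n]$. By Steps 1 and 3,
\[
\Lambda_n:=w_T\sum_xe^{-v_x-1}=e^{-1}z_TI_T\ \to\ c_-\int e^f\,dZ_-
\]
in distribution, where $c_-=z_\infty/e$. In particular, $\sum_xe^{-v_x}$ is tight.

Let $\wh h(x)$ be the value of $h_T(x)$ after all hits at distance greater than $30T$ from $x$ have been deleted. Let
\[
A_x=\{\wh h(x)<-v_x,\ \tau_x>v_x-a\}.
\]
By Lemma \ref{lem:h} (ii) and \eqref{tail2}, the events $\bigcup_xA_x$ and $\bigcup_x\{h_T(x)<-v_x\}$ differ by an event whose probability tends to 0. By \eqref{tail1}, $\sum_x\P(A_x)=(1+o(1))\Lambda_n$.

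The event $A_x$ is independent of the family $\{A_z:\dist(x,z)>60T\}$. The Chen--Stein bound \cite[Theorem 1]{AGG} therefore gives
\[
\Bigl|\P\Bigl(\bigcap_xA_x^c\Bigr)-e^{-\sum_x\P(A_x)}\Bigr|
\le\sum_{\dist(x,z)\le60T}\Bigl(\P(A_x)\P(A_z)+\bone_{\{x\ne z\}}\P(A_x\cap A_z)\Bigr).
\]
The $\tau_x$ are independent. So each summand is at most $2e^{-v_x-v_z+2a}\le n^{-1/2}e^{-v_x}$, for large $n$. The right hand side is at most $CT^2n^{-1/2}\sum_xe^{-v_x}$, which tends to 0 in probability. Taking the expectation over $\varphi_T$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Y}]
We use $\calR$ and $\gamma$ from the proof of Lemma \ref{lem:h}. Since $Y_T\ge-T$, we may assume that $T$ is so large that $2\gamma T^{-2}(1+T)\le1/2$. By linearity, \eqref{moved} holds with $\mu_0=P\bone_0=\calT_0\bone_0$. So $Y_t$ is a martingale and $Y_t+t$ is the mass moved up to time $t$. Let $\sigma$ be the first time this mass exceeds $T$.

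Sum \eqref{resolv} over the hits, including the initial application of $\calT_0$. For $t\le\sigma$, this gives
\begin{equation}\label{budget}
\langle\mu_{t-},\calR\mu_{t-}\rangle\le\gamma-\tfrac12-[Y]_{t-}.
\end{equation}
If $Y$ has a jump $m$ at time $t$, the left hand side is at least $\gamma m^2$. Suppose that this is the $k$-th jump greater than $1/2$. Then $2\gamma(1-m)\ge\gamma(1-m^2)\ge\frac12+\frac{k-1}4$, so $1-m\ge k/(8\gamma)$. Let $b=1+1/(16\gamma)\le9/8$. For this jump we obtain
\[
(1-bm)e^{bm}\ge k/(16\gamma).
\]
For jumps $m\le1/2$ we have $(1-bm)e^{bm}\ge e^{-Cm^2}$.

It follows that the stochastic exponential $e^{-bY_t}\prod_m(1-bm)e^{bm}$, stopped at $\sigma$, is a positive local martingale. So its mean at time $T$ is at most 1. On the event $\{Y_T\le0\}$ we have $\sigma>T$ and, by \eqref{budget}, $[Y]_T\le\gamma$. If there are $k$ jumps greater than $1/2$ up to time $T$, then on this event
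\[
\prod_m(1-bm)e^{bm}\ge e^{-C\gamma}\frac{k!}{(16\gamma)^k}\ge e^{-(C+16)\gamma}.
\]
Hence $\E e^{-bY_T}\le1+e^{C\gamma}$. Since $\gamma\le C\log(2T)$, the lemma follows from Jensen's inequality.
\end{proof}

\begin{remark}
(i) Step 4 of the proof of Theorem \ref{thm:min} shows that, with probability tending to 1, every vertex where $U$ is minimal has not been hit for a time of at least $(0.7-o(1))\log n$.

(ii) The measures $Z_\pm$ depend only on the continuum free field. The constants $c_\pm$ depend on the meteor process at microscopic scales. We obtain them as limits and do not know closed formulas for them.
\end{remark}

\end{document}
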